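\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty}
\sectionfont{\centering\sc\normalsize}
\subsectionfont{\bf\normalsize}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\pf{\noindent\textbf{Proof: }}
\def\rmk{\noindent\textbf{Remark: }}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\HH{\mathbb H}\def\MM{\mathbb M}
\def\cH{\mathcal H}\def\cO{\mathcal O}\def\cA{\mathcal A}
\def\fa{\mathfrak a}\def\fK{\mathfrak K}
\def\hat{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\begin{center}\large\sc Depth-zero endoscopic character identities\\ in every residual characteristic\end{center}
\begin{center}
Claude\\
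Autonomous unpublished manuscript
\end{center}

The depth-zero supercuspidal $L$-packets of DeBacker and Reeder \cite{DR09} are defined over every finite extension $F$ of $\Q_p$. Their stability and their endoscopic character identities were proved in \cite{DR09} and \cite{Kal11} for large $p$. We prove both with no hypothesis on $p$, on the size of the residue field, or on the ramification of $F/\Q_p$.

Let $G$ be an unramified group over $F$, and let $H$ be an unramified endoscopic group attached to $s\in\hat G$. Let $\varphi^H$ be a parameter for $H$ with image $\varphi$ in ${}^LG$, and assume that both are TRSELP in the sense of \cite{DR09}. Write $\mathcal S\Theta_{\varphi^H}$ for the sum of the characters in the packet of $\varphi^H$, and $\Theta^s_\varphi$ for the $s$-unstable character of the packet of $\varphi$. The identity in question is
\[
\Theta^s_\varphi(\gamma)=\sum_{\gamma^H}\Delta_\psi(\gamma^H,\gamma)\frac{D_H(\gamma^H)^2}{D_G(\gamma)^2}\,\mathcal S\Theta_{\varphi^H}(\gamma^H),
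\]
where $\Delta_\psi$ is the Whittaker-normalized transfer factor. Kaletha \cite{Kal11} proves it for $G$ and its pure inner twists under the assumptions
\[
q\ge |R^+|,\qquad p\ge(2+e)\max(n_G,n_H),\qquad p\ge 2+e_G .
\]
Here $q$ is the size of the residue field, $R^+$ is the set of positive roots, $n_G$ and $n_H$ are the minimal dimensions of faithful representations, and $e$, $e_G$ are ramification degrees over $\Q_p$. Our main result, Theorem \ref{thm:char}, removes all three assumptions. It also allows non-singular characters in place of regular ones, and inner twists coming from basic isocrystals.

We deduce it from Theorem \ref{thm:DL}, which computes the endoscopic transfer of all Deligne--Lusztig functions. This transfer was conjectured by Kottwitz for unipotent functions on split adjoint groups. Kazhdan and Varshavsky \cite{KV12} generalized and proved it when $p$ does not divide the order of the Weyl group and the Lie algebra of the finite torus has a rational strongly regular element. They remark that it should hold for all $p$, but that their method does not give this.

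The earlier proofs pass to the Lie algebra by a logarithm or a quasi-logarithm, and this is where $p$ must be large. We work on the group throughout. By Shintani descent, unipotent Deligne--Lusztig functions are controlled by the Iwahori--Hecke algebra of $G(E)$, for $E/F$ unramified of large degree. A stable character of $H(F)$ lifts to a twisted character of $G(E)$. We show that the Iwahori-fixed part of this lift is determined by the Jacquet module of the stable character, and we compute it by deforming the Hecke algebra to a group algebra.

Sections \ref{sec:not} and \ref{sec:main} contain the notation, the results, and the theorems on endoscopy that we quote. Section \ref{sec:hecke} concerns Hecke algebras only. In Section \ref{sec:lift} we evaluate the lift of a stable character on unipotent Deligne--Lusztig functions. Section \ref{sec:DL} proves Theorem \ref{thm:DL}. There the descent of transfer factors, for which \cite{Hal93} needs large $p$, is deduced from the fundamental lemma. The character identities follow in Section \ref{sec:char}.

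We mention some related work and the sources of our tools. Fintzen, Kaletha and Spice \cite{FKS23} prove character identities for a much larger class of supercuspidal packets, again for large $p$. Endoscopic decompositions of the packets considered here are obtained in \cite{KV06} and, over function fields, in \cite{BV21}, also under restrictions on $p$. Reaching small $p$ by spectral arguments and Jacquet modules is the method used for spherical functions in \cite{Hal95} and \cite{LMW18}. Our counting argument is that of \cite{Kot86a} and \cite{DM85}. Lemma \ref{lem:indep} is a twisted form of a theorem of Evens and Mirkovi\'c \cite{EM97}. Lemma \ref{lem:deform} adapts the reduction and scaling constructions of \cite{Lus89}, \cite{Opd04} and \cite{Sol12}, and Lemma \ref{lem:jacquet} is a twisted form of a formula of Hiraga \cite{Hir04}. We do not treat function fields, ramified groups, or positive depth.

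\section{Notation}\label{sec:not}

The field $F$ is a finite extension of $\Q_p$, with ring of integers $O$, uniformizer $\varpi$, residue field $k$ of cardinality $q$, and absolute Galois group $\Gamma$. The completed maximal unramified extension is $L$, with Frobenius automorphism $\sigma$.

The group $G$ is unramified. We fix a reductive model and a pinning $(T_0,B_0,\{X_\alpha\})$ over $O$, and put $K=G(O)$. Let $R\supset R^+$ be the roots and $W$ the Weyl group, and put
\[
X=X_*(T_0),\qquad \fa=\Hom(X,\R),\qquad \hat T=\Hom(X,\C^\times).
\]
The maximal compact subgroup of $\hat T$ is $\hat T_c$. For $t\in\hat T$ put $R_t=\{\alpha\in R: t(\alpha^\vee)=1\}$ and $R_t^+=R_t\cap R^+$, and let $W_t$ be the Weyl group of $R_t$. If the center $Z_G$ is connected, then $W_t$ is the full stabilizer of $t$ in $W$, by a theorem of Steinberg.

We write $A_G$ for the maximal split central torus, $r_G$ for the split rank, and $G_t$ for the connected centralizer of $t\in G$. Put $D_G(\gamma)=|\det(1-\Ad\gamma\mid\mathfrak g/\mathfrak g_\gamma)|^{1/2}$. A virtual character is a finite complex linear combination of irreducible characters, and $r_P$ is the normalized Jacquet functor. A function defined on a parahoric subgroup is extended by zero, and is integrated with the Haar measure that gives this subgroup volume $1$. Orbital integrals at related elements use the same measure on the centralizer.

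\section{Statement of the main results}\label{sec:main}

\subsection{Inner twists and transfer factors}\label{sec:twists}

A basic element $b\in G(L)$ defines an inner form $G_b$, with $G_b(F)=\{g\in G(L): b\sigma(g)b^{-1}=g\}$. The pure inner twists are those with trivial Newton point. For a torus $S$ over $F$, the group $B(S)$ of $\sigma$-conjugacy classes in $S(L)$ is $X_*(S)_\Gamma$, so elements of $\hat S^\Gamma$ are characters of $B(S)$. If $S\subset G$, let $B(S)_b$ be the set of classes that map to the class of $b$.

Let $\gamma\in G(F)$ be strongly regular with centralizer $S$. For $\mu\in B(S)_b$, choose $g\in G(L)$ such that $g^{-1}b\sigma(g)$ lies in $S(L)$ and has class $\mu$. Put $\gamma_\mu=g\gamma g^{-1}$ and $\inv(\gamma,\gamma_\mu)=\mu$. The $\gamma_\mu$ represent the conjugacy classes in $G_b(F)$ that are stably conjugate to $\gamma$, and every strongly regular class arises from some $\gamma$. For $\kappa\in\hat S^\Gamma$ put
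\[
O^\kappa_\gamma(f)=\sum_{\mu\in B(S)_b}\kappa(\mu)\,O_{\gamma_\mu}(f).
\]
When $b=1$ and $\kappa=1$ we write $SO_\gamma$.

Let $(H,s,{}^L\eta)$ be an extended endoscopic triple, with $s\in Z(\hat H)^\Gamma$, $H$ unramified, and ${}^L\eta$ trivial on inertia. Let $\Delta_0$ be the transfer factor of \cite{LS87}, including $\Delta_{IV}=D_G/D_H$, normalized by our pinning as in \cite[\S7]{Hal93}. Let $\kappa=s^{\pm1}$, with the sign for which
\[
\Delta_b(\gamma^H,\gamma_\mu)=\Delta_0(\gamma^H,\gamma)\,\kappa(\mu)
\]
holds when $b=1$ and $\Delta_b=\Delta_0$. For general $b$ this formula defines a transfer factor for $G_b$ (\cite[\S2.2]{Kal11}, \cite{Kal14}). For a stable function $\Theta$ on $H(F)$ and $\gamma'\in G_b(F)$ put
\[
\Lift_b\Theta(\gamma')=\sum_{\gamma^H}\Delta_b(\gamma^H,\gamma')\frac{D_H(\gamma^H)^2}{D_G(\gamma')^2}\,\Theta(\gamma^H),
\]
the sum being over stable classes. As distributions, $\Lift_b\Theta(f)=\Theta(f^H)$ whenever $f^H$ is a transfer of $f$.

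We fix $K_H$, $T_0^H$, $B_0^H$ as for $G$, and identify $X_*(T_0^H)$ with $X$ so that $R_H^+=R_\kappa^+$. The Frobenius of $H$ then acts on $X$ by an element $\sigma_H\in W\sigma$ that fixes $\kappa$ and $R_H^+$. Another choice of ${}^L\eta$ multiplies $\Delta_0$ by an unramified character of $H(F)$, that is, by one that is trivial on the kernel of the Kottwitz homomorphism. This does not affect the validity of our statements. We therefore assume, by \cite[Lemma 6.1]{Hal93}, that ${}^L\eta(\sigma^r)=\sigma^r$ for all sufficiently divisible $r$.

\subsection{Deligne--Lusztig functions}

Let $T\subset G$ be a maximal torus defined over $O$, let $b\in T(L)$ be basic in $G$, and let $\theta$ be a character of $T(k)$. Then $T$ is also a maximal torus of $G_b$. Up to isomorphism, every unramified maximal torus of every $G_b$ arises in this way. Choose a point $y$ of the building of $G_b$ over $F$ that lies in the apartment of $T$. Let $K_y$ be its parahoric subgroup, with reductive quotient $\mathsf G_y$. We define $f^G_{T,b,\theta}$ to be the inflation to $K_y$ of the Deligne--Lusztig character $R_T^\theta$ of $\mathsf G_y(k)$. All statements hold for every choice of $y$.

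Let $\Xi(T)$ be the set of stable classes of admissible embeddings $T\to H$. Each $\xi\in\Xi(T)$ contains an embedding defined over $O$, unique up to $K_H$-conjugacy. It gives a Deligne--Lusztig function $f^H_{\xi,\theta}$ on $K_H$, and it transports $\kappa$ to an element $\kappa_\xi\in\hat T^\Gamma$.

\begin{thm}\label{thm:DL}
Let $F$ be any finite extension of $\Q_p$. For related strongly $G$-regular elements $\gamma^H\in H(F)$ and $\gamma\in G(F)$,
\begin{equation}\label{eq:DL}
\Delta_0(\gamma^H,\gamma)\,O^\kappa_\gamma(f^G_{T,b,\theta})=\sum_{\xi\in\Xi(T)}\kappa_\xi(b)\,SO_{\gamma^H}(f^H_{\xi,\theta}).
\end{equation}
\end{thm}

For ramified endoscopic groups the transfer is zero; see Lemma \ref{lem:ram}.

\subsection{The character identities}

Now assume that $T$ is elliptic in $G$, and fix an admissible embedding $T\subset H$ over $O$. Then $A_H=A_G=:A$. Let $\theta$ be a depth-zero character of $T(F)$ that is non-singular on $T(k)$ \cite[5.15]{DL76}.

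Let $b$ be basic and $\lambda\in B(T)_b$. A representative of $\lambda$ in $T(L)$ gives $G_\lambda\cong G_b$, and the point $y$ is now unique in the reduced building. The function $(-1)^{r_{G_b}-\dim A}R_T^\theta$ is the character of a cuspidal representation of $\mathsf G_y(k)$. Extend this representation to $A(F)K_y$ by $\theta$, and let $\pi_\lambda$ be its compact induction to $G_b(F)$. This is a supercuspidal representation of finite length. Put
\[
\Theta^\kappa_{b,\theta}=(-1)^{r_G-r_{G_b}}\sum_{\lambda\in B(T)_b}\kappa(\lambda)\,\Theta_{\pi_\lambda}.
\]
Let $\lambda^G$ be the character of $A(F)$ given by $\Delta_0(z\gamma^H,z\gamma)=\lambda^G(z)\Delta_0(\gamma^H,\gamma)$. Let $\theta^H$ be the character of $T(F)=A(F)T(O)$ that equals $\theta$ on $T(O)$ and $\theta/\lambda^G$ on $A(F)$. Let $\mathcal S\Theta_{\theta^H}$ be the sum above, formed for the group $H$ with $b=1$ and $\kappa=1$.

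\begin{thm}\label{thm:char}
Let $F$ be any finite extension of $\Q_p$. Then $\mathcal S\Theta_{\theta^H}$ is stable, and on all strongly regular elements of $G_b(F)$ we have
\[
\Theta^\kappa_{b,\theta}=(-1)^{r_G-r_H}\Lift_b\mathcal S\Theta_{\theta^H}.
\]
\end{thm}

\begin{cor}
The $L$-packets of \cite{DR09} are stable, and the character identities of \cite[\S3.4]{Kal11} hold, over every finite extension of $\Q_p$.
\end{cor}

\pf In the notation of \cite{Kal11}, take $T=S_0$. The packet of $\varphi$ consists of the $\pi_\lambda$, and by \cite[\S5.2]{Kal11} the coefficient of $\pi_\lambda$ in the $s$-unstable character is the one used above. The characters attached to $\varphi$ and $\varphi^H$ are related as above by \cite[\S6.1]{Kal11}. Finally $\Delta_\psi=\epsilon_L(V,\psi)\Delta_0$, and $\epsilon_L(V,\psi)=(-1)^{r_G-r_H}$ by the first two lemmas of \cite[\S4]{Kal11}. The proofs of these facts use no restriction on $p$.\qed

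\subsection{Results on endoscopy}

The following theorems hold for all $p$. Their twisted counterparts are quoted in Section \ref{sec:bc}.
\begin{itemize}
\item[(E1)] Every test function on $G_b(F)$ has a transfer to $H(F)$, and $1_{K_H}$ is a transfer of $1_K$ \cite{Ngo10,Wal06,Wal97,Hal95}.
\item[(E2)] Stable tempered virtual characters are spanned by parabolic inductions of stable elliptic ones. A test function on which they all vanish has zero stable orbital integrals \cite{Art96}, \cite[Ch.~XI]{MW16}.
\item[(E3)] A combination $\Theta$ of elliptic tempered characters of $H(F)$ is stable if it is stable on the elliptic set. Suppose moreover that $H$ is elliptic. Then a combination of elliptic tempered characters of $G_b(F)$ that agrees with $\Lift_b\Theta$ on the elliptic set is equal to it \cite[Theorems 6.1, 6.2]{Art96}.
\end{itemize}

\section{Twisted modules over Hecke algebras}\label{sec:hecke}

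\subsection{Graded Hecke algebras}

Let $R'\subset R$ be a root subsystem, with positive roots $R'\cap R^+$ and Weyl group $W'$. The graded Hecke algebra $\HH(R')$ is generated by $\C[W']$ and $\mathrm{Sym}(X_\C)$, with the relations
\[
s_\beta x-s_\beta(x)s_\beta=\langle\beta,x\rangle\qquad(x\in X,\ \beta\text{ simple in }R').
\]
Let $\sigma'$ be an automorphism of finite order of this based root datum. A \emph{twisted module} is a finite-dimensional module $\MM$ whose weights lie in $\fa$, with a compatible operator $\sigma'$ of finite order. Its \emph{twisted character} is $h\mapsto\tr(h\sigma'\mid\MM)$. Its \emph{exponent function} is $\nu\mapsto\tr(\sigma'\mid\MM_\nu)$, where $\nu\in\fa^{\sigma'}$ and $\MM_\nu$ is the generalized weight space. A virtual twisted module is a complex linear combination of twisted modules.

\begin{lem}\label{lem:indep}
A virtual twisted module with zero exponent function has zero twisted character.
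\end{lem}

\pf An irreducible twisted module that is reducible over $\HH(R')$ has zero twisted character and zero exponent function. So it suffices to consider twisted modules $\MM_1,\dots,\MM_n$ that are irreducible and pairwise non-isomorphic over $\HH(R')$, and to prove that their exponent functions are linearly independent. We use induction on the rank of $R'$. Suppose there is a relation with all coefficients non-zero. The weights of $\MM_i$ have a common projection to $\fa^{W'}$, and we may assume it is the same point $\nu_0$ for all $i$.

Fix an inner product on $\fa$ invariant under $W'$ and $\sigma'$, and let $\nu^+$ denote the dominant point nearest to $\nu$. The Langlands classification (\cite{Eve96}, \cite[Theorem 2.4]{KR02}) says the following about an irreducible module $\MM$. Among the points $\nu^+$, for $\nu$ a weight of $\MM$, there is a unique one $\lambda(\MM)$ of maximal length. The sum $\mathbb U$ of the weight spaces with $\nu^+=\lambda(\MM)$ is irreducible over the algebra of the roots orthogonal to $\lambda(\MM)$, and $\mathbb U$ determines $\MM$.

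Let $\lambda$ have maximal length among the $\lambda(\MM_i)$. It is fixed by $\sigma'$. Restricting our relation to the $\nu$ with $\nu^+=\lambda$ gives a relation among the $\mathbb U_i$ with $\lambda(\MM_i)=\lambda$. By induction this is impossible unless $\lambda=\nu_0$. Hence all weights of all $\MM_i$ lie in $\nu_0-C$, where $C$ is the cone spanned by the positive roots.

The involution $s_\beta\mapsto-s_\beta$, $x\mapsto-x$ commutes with $\sigma'$ and negates the weights. Applying the same argument after this involution, we find that all weights also lie in $\nu_0+C$. So $\nu_0$ is the only weight. The principal series module with weight $\nu_0$ is irreducible \cite[Theorem 2.10]{KR02}. Thus $n=1$ and $\MM_1$ is this module. It is $\C[W']$, with $\sigma'$ acting by a non-zero multiple of conjugation. The trace of $\sigma'$ is therefore a non-zero multiple of $|W'^{\sigma'}|$, a contradiction.\qed

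\subsection{Deformation of affine Hecke algebras}

In this subsection $Z_G$ is connected. For $Q>0$, let $\cH(Q)$ be the Hecke algebra of $\widetilde W=X\rtimes W$ with parameter $Q$. It has the basis $T_w$ and the Bernstein subalgebra $\C[X]$, with basis $\theta_x$. For $\alpha$ simple and $f\in\C[X]$ we have
\begin{equation}\label{eq:bern}
T_{s_\alpha}f-s_\alpha(f)T_{s_\alpha}=(Q-1)\frac{f-s_\alpha(f)}{1-\theta_{-\alpha^\vee}} .
\end{equation}
For a standard Levi subgroup $M$, let $\cH_M$ be the subalgebra generated by $\C[X]$ and the $T_w$ with $w\in W_M$. Let $e_M$ be the idempotent proportional to $\sum_{w\in W_M}T_w$.

Fix $Q>1$. Let $V$ be a twisted $\cH(Q)$-module, by which we mean a finite-dimensional module with a compatible operator $\sigma$ of finite order. For $t\in\hat T_c$ and $\nu\in\fa$, let $V_{t,\nu}$ be the generalized weight space of weight $tQ^\nu$. Put $V[t]=\bigoplus_\nu V_{t,\nu}$. For a $W_M$-orbit $c$ of pairs $(t,\nu)$, put $V_c=\bigoplus_{(t,\nu)\in c}V_{t,\nu}$. If the orbit $Wt$ is $\sigma$-stable, let $\sigma_t$ be the unique element of $W\sigma$ that fixes $t$ and $R_t^+$.

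\begin{lem}\label{lem:deform}
There are actions $\rho_\epsilon$ of $\cH(e^\epsilon)$ on $V$, for $\epsilon\in\R$, which are continuous in $\epsilon$ and compatible with $\sigma$. The given action is $\rho_{\log Q}$, and the following hold.
\begin{enumerate}
\item Under the action $\rho_0$ of $\widetilde W$, an element $x\in X$ acts on $V[t]$ by the scalar $t(x)$, and $w\in W$ maps $V[t]$ to $V[wt]$.
\item If $v\in W$ and $vR_t^+\subset R^+$, then $\rho_0(v)V_{t,\nu}=V_{vt,v\nu}$.
\item If $Wt$ is $\sigma$-stable, then $V[t]$ is a twisted module for $(\HH(R_t),\sigma_t)$ with weight spaces $V_{t,\nu}$, on which $W_t$ and $\sigma_t$ act through $\rho_0$.
\item Each $V_c$ is stable under $\rho_\epsilon(\cH_M)$ for all $\epsilon$.
\end{enumerate}
\end{lem}

\pf Let $\Omega\subset\hat T_c$ be a finite set, stable under $W$ and $\sigma$, that contains all $t$ with $V[t]\ne0$. Let $\cO$ be the ring of complex-valued real-analytic functions on $\Omega\times\fa$. Let $\mathcal M$ be its total ring of fractions, and $1_t\in\cO$ the idempotent of $\{t\}\times\fa$. For $\alpha$ simple and $\epsilon\neq0$, write $a=\langle\nu,\alpha^\vee\rangle$ and define
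\[
c_{\alpha,\epsilon}=\frac{t(\alpha^\vee)e^{\epsilon(a+1)}-1}{t(\alpha^\vee)e^{\epsilon a}-1},\qquad
c_{\alpha,0}=\begin{cases}(a+1)/a&\text{if }t(\alpha^\vee)=1,\\ 1&\text{otherwise.}\end{cases}
\]
The ratio $c_{\alpha,\epsilon}/c_{\alpha,0}$ extends to a nowhere vanishing analytic function of $(\epsilon,t,\nu)$, equal to $1$ at $\epsilon=0$. Indeed, $|t(\alpha^\vee)|=1$, and $(e^u-1)/u$ has no real zero. In $\mathcal M\rtimes W$ put
\[
\rho_\epsilon(\theta_x)=t(x)e^{\epsilon\langle\nu,x\rangle},\qquad
\rho_\epsilon(T_{s_\alpha})=(1+s_\alpha)c_{\alpha,\epsilon}-1 .
\]
For $\epsilon\ne0$ this is the usual embedding of $\cH(e^\epsilon)$ in $\C(X)\rtimes W$, followed by a change of variables. So it is a homomorphism, and by continuity so is $\rho_0$.

The algebra $\mathbb B$ generated by $\cO$ and the $\rho_\epsilon(T_{s_\alpha})$ does not depend on $\epsilon$. Taking $\epsilon=\log Q$, it is $\bigoplus_{w\in W}\cO\rho_\epsilon(T_w)$, with multiplication governed by \eqref{eq:bern}. The map $(t,\nu)\mapsto tQ^\nu$ is injective and is a local isomorphism after complexification. Hence $\cO$ acts on $V$ through Taylor expansions at the weights. An element of $\cO$ can be matched to any order at finitely many points by an element of $\C[X]$. So \eqref{eq:bern} holds on $V$ for $f\in\cO$, and $V$ is a $\mathbb B$-module. This defines the actions $\rho_\epsilon$.

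Assertion 1 follows from the formulas. Assertion 4 holds because $\cO^{W_M}$ commutes with $\rho_\epsilon(\cH_M)$. If $\alpha$ is simple and $\alpha\notin R_t$, then $\rho_0(s_\alpha)1_t=s_\alpha1_t$. Applying this along a reduced expression gives $\rho_0(v)1_t=v1_t$ whenever $vR_t^+\subset R^+$, which proves assertion 2. The same identity shows that $\sigma_t$ acts on $\cO1_t$ in the natural way.

Finally, let $\beta$ be simple in $R_t$. There is $v\in W$ such that $vR_t^+\subset R^+$ and $v\beta$ is simple in $R$. Conjugating by $v$ gives
\[
\rho_0(s_\beta)1_t=\Big((1+s_\beta)\frac{\beta^\vee+1}{\beta^\vee}-1\Big)1_t ,
\]
where elements of $X$ are viewed as linear functions on $\fa$. This operator satisfies the defining relation of $\HH(R_t)$, which proves assertion 3.\qed

\medskip
Put $\zeta_t=\sum_{\beta\in R_t^+}\beta^\vee$. If $v\zeta_t$ is dominant, then $vR_t^+\subset R^+$ and $\zeta_{vt}=v\zeta_t$. So each $W$-orbit in $\hat T_c$ contains a point $t$ with $\zeta_t$ dominant.

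\begin{lem}\label{lem:sph}
Suppose that $Wt$ is $\sigma$-stable and $\zeta_t$ is dominant. Let $M$ be the centralizer of $\zeta_t$. Then $M$ is $\sigma$-stable, $\sigma_t\in W_M\sigma$, and $R_M\cap R_t=\emptyset$. For $\nu\in\fa^{\sigma_t}$ and $c=W_M\cdot(t,\nu)$ we have
\[
\tr(e_M\sigma\mid V_c)=\tr(\sigma_t\mid V_{t,\nu}).
\]
\end{lem}

\pf The element $\sigma_t$ fixes $\zeta_t$, so $\sigma\zeta_t$ is a dominant $W$-conjugate of $\zeta_t$. Hence $\sigma\zeta_t=\zeta_t$ and $\sigma_t\in W_M\sigma$. No root of $R_t$ is orthogonal to $\zeta_t$. Therefore $W_M\cap W_t=1$, and each element of $W_M$ maps $R_t^+$ into $R^+$.

The idempotents $\rho_\epsilon(e_M)$ on $V_c$ vary continuously and commute with $\sigma$, which has finite order. So $\tr(\rho_\epsilon(e_M)\sigma\mid V_c)$ is constant, and we compute it at $\epsilon=0$. By Lemma \ref{lem:deform}, $V_c=\bigoplus_{m\in W_M}\rho_0(m)V_{t,\nu}$. Its $W_M$-invariants are isomorphic to $V_{t,\nu}$, with $\sigma$ acting as $\sigma_t$.\qed

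\begin{lem}\label{lem:tits}
Let $\tau\in\widetilde W$ have length zero, with $\tau\sigma$ of finite order. Let $J$ be a $\tau\sigma$-stable set of simple affine reflections generating a finite group $W_J$, and let $w\in W_J$. There is a Laurent polynomial $P$ with
\[
\tr(\rho_\epsilon(T_{w\tau})\sigma\mid V)=P(e^{\epsilon/2})\qquad(\epsilon\in\R).
\]
It depends only on the function $w'\mapsto\tr(\rho_0(w'\tau)\sigma\mid V)$ on $W_J$, and it does so linearly.
\end{lem}

\pf The Hecke algebra of $W_J$, extended by $T_\tau\sigma$, is semisimple for all real $\epsilon$. Its irreducible characters are specializations of generic characters whose values are Laurent polynomials in $e^{\epsilon/2}$ \cite[Ch.~3]{Lus84}. By continuity, their multiplicities in $V$ do not depend on $\epsilon$. On the coset $W_J\tau\sigma$ only the extensions of irreducible characters of $W_J$ contribute. Two extensions of the same character are proportional there, and extensions of distinct characters are linearly independent at $\epsilon=0$.\qed

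\section{A formula for the lift of a stable character}\label{sec:lift}

\subsection{Base change}\label{sec:bc}

The \emph{exponents} of an irreducible representation of $H(F)$ are the characters of $T_0^H(F)$ in its normalized Jacquet module along $B_0^H$. A stable tempered virtual character $\Theta$ is said to be of \emph{finite type} if each irreducible constituent has a central character of finite order, and each unramified exponent $\chi$ of each constituent has $\chi/|\chi|$ of finite order.

\begin{lem}\label{lem:dense}
A test function on $H(F)$ on which all $\Theta$ of finite type vanish has zero stable orbital integrals.
\end{lem}

\pf By (E2), it suffices to consider the induction of $\Theta_1\otimes\omega$, where $\Theta_1$ is stable and elliptic on a Levi subgroup $H_1$ and $\omega$ is unramified. We may assume that $\Theta_1$ has a central character of finite order. The value on a test function is a regular function of $\omega$, so we may take $\omega$ of finite order too.

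We claim that the induced character is then of finite type. Each constituent of $\Theta_1$ occurs in the induction of a discrete series representation $\delta$ of a Levi subgroup of $H_1$, and $\delta$ is fixed by an elliptic Weyl element. So $\delta$ has a central character of finite order. The unramified exponents of $\delta$ are residual points \cite{Opd04}, and the unitary part of a residual point has finite order modulo the center.\qed

\medskip
For an unramified character $\chi$ of $T_0^H(F)$, define $\nu_\chi\in\fa^{\sigma_H}$ by $|\chi(x(\varpi))|=q^{\langle\nu_\chi,x\rangle}$ for $x\in X^{\sigma_H}$. Let $n_\Theta(\nu)$ be the sum of the coefficients in $r_{B_0^H}\Theta$ of the unramified $\chi$ with $\nu_\chi=\nu$.

Let $E/F$ be unramified of degree $r$, and put $Q=q^r$. We always assume that $r$ is sufficiently divisible. In particular $E$ splits $G$ and $H$, and ${}^L\eta(\sigma^r)=\sigma^r$. If $\Theta$ is of finite type, we also require that each unramified exponent $\chi$ of each constituent satisfies
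\begin{equation}\label{eq:real}
\chi\circ N_{E/F}=Q^{\nu_\chi}\quad\text{in }\hat T .
\end{equation}
Here $\hat T$ is viewed as the group of unramified characters of $T_0^H(E)=T_0(E)$.

Let $\delta\in G(E)$, and suppose that $N\delta=\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)$ is strongly regular. Choose $\gamma\in G(F)$ and $c\in G(L)$ with $N\delta=c^{-1}\gamma c$, and let $S$ be the centralizer of $\gamma$. The element $c\delta\sigma(c)^{-1}$ lies in $S(L)$; let $\alpha(\gamma,\delta)\in B(S)$ be its class. Put
\[
\Lift_E\Theta(\delta)=\sum_{\gamma^H}\Delta_0(\gamma^H,\gamma)\,\kappa(\alpha(\gamma,\delta))\,\frac{D_H(\gamma^H)^2}{D_G(\gamma)^2}\,\Theta(\gamma^H).
\]
If $\delta=a^{-1}b\sigma(a)$ with $b$ basic and $a\in G(L)$, then $\gamma'=aN\delta\,a^{-1}$ lies in $G_b(F)$ and $\inv(\gamma,\gamma')=\alpha(\gamma,\delta)$. Hence
\begin{equation}\label{eq:EtoF}
\Lift_E\Theta(\delta)=\Lift_b\Theta(\gamma').
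\end{equation}

Kottwitz proved that $\Delta_0(\gamma^H,\gamma)\kappa(\alpha(\gamma,\delta))$ is the transfer factor of an unramified twisted endoscopic datum for $(\mathrm{Res}_{E/F}G,\sigma)$ with group $H$; see \cite[\S\S A.1--A.2]{Kot10}, and \cite{KS12} for the signs. We can therefore apply the following two theorems, both valid for all $p$.
\begin{itemize}
\item[(B1)] \emph{Spectral transfer} \cite[Ch.~XI]{MW16}. If $\Theta$ is a stable tempered virtual character, then $\Lift_E\Theta$ is a finite linear combination of twisted characters $\delta\mapsto\tr\pi(\delta\sigma)$ of irreducible representations $\pi$ of $G(E)\rtimes\mathrm{Gal}(E/F)$.
\item[(B2)] \emph{The twisted fundamental lemma} \cite{LMW18,LW17}. Let $\Theta=\sum m_\pi\Theta_\pi$ be a stable virtual character. Let $\phi$ be a spherical function on $G(E)$ with Satake transform $z\in\C[X]^W$. Then
\[
\int_{G(E)}\Lift_E\Theta(\delta)\phi(\delta)\,d\delta=\sum_\pi m_\pi\, z\big(\kappa\cdot(\chi_\pi\circ N_{E/F})\big).
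\]
Here $\pi$ runs over the $K_H$-spherical constituents, and $\pi$ is a subquotient of the principal series of $\chi_\pi$.
\end{itemize}
We have stated (B2) in its dual form. The exponent of $\kappa$ in it can be read off from the case of tori. The normalizing constant can be checked on the unit element, using (E1) and the counting argument of Section \ref{sec:shintani}.

\subsection{Jacquet modules}

Let $P$ be a $\sigma$-stable standard parabolic subgroup with Levi factor $M$. Consider the double cosets in $W_M\backslash W/W_H$ that are stable under $v\mapsto\sigma v\sigma_H^{-1}$. Let $\mathcal D_M$ be a set of representatives $v$ for them, chosen so that $vR_H^+\subset R^+$.

For such $v$, the roots $R_H\cap v^{-1}R_P$ define a standard parabolic subgroup $P_v$ of $H$, with Levi factor $H_v$. Conjugate standard parabolic subgroups coincide, so two such representatives of one double coset differ by $W_M$ on the left. Hence $v\sigma_Hv^{-1}\in W_M\sigma$. Thus $P_v$ is defined over $F$, and $H_v$ is an unramified endoscopic group of $M$, with element $v\kappa$. We write $\Lift^v_E$ for the corresponding lift to $M(E)$.

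\begin{lem}\label{lem:jacquet}
Let $\Theta$ be a stable tempered virtual character. Then each $r_{P_v}\Theta$ is stable, and
\[
r_P(\Lift_E\Theta)=\sum_{v\in\mathcal D_M}\Lift_E^v(r_{P_v}\Theta).
\]
\end{lem}

\pf Call $\delta\in M(E)$ contracting if $N\delta$ contracts the unipotent radical of $P$. For such $\delta$, the twisted form of Casselman's theorem \cite{HL17} gives
\[
D_M(N\delta)\,r_P(\Lift_E\Theta)(\delta)=D_G(N\delta)\Lift_E\Theta(\delta).
\]
Choose $\gamma\in M(F)$ conjugate in $M$ to $N\delta$. The stable classes $\gamma^H$ related to $\gamma$ are the fixed points of a Galois action on $W/W_H$. This action differs from $v\mapsto\sigma v\sigma_H^{-1}$ by left multiplication by elements of $W_M$. Sorting the fixed points by double cosets, we obtain the disjoint union over $v\in\mathcal D_M$ of the stable classes in $H_v(F)$ related to $\gamma$.

Each of these classes is contracting for $P_v$, so $D_H\Theta=D_{H_v}\,r_{P_v}\Theta$ on it. The factors $\Delta_0/\Delta_{IV}$ for $(G,H)$ and for $(M,H_v)$ agree \cite[\S9]{Hal93}, and so do the terms $\kappa(\alpha(\gamma,\delta))$. This proves both assertions on contracting elements.

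For general $\delta$, take $a\in A_M(F)$ strictly contracting. At $a^n\delta$ both sides are finite sums of exponentials in $n$. They agree for large $n$, and hence for $n=0$. Stability extends to all elements in the same way.\qed

\medskip
For the rest of Section \ref{sec:lift} we assume that $Z_G$ is connected and anisotropic, that $\kappa$ has finite order, and that $\Theta$ is of finite type. Note that $\sigma_\kappa=\sigma_H$. Taking Iwahori-fixed vectors in (B1) gives a virtual twisted $\cH(Q)$-module $V$, which depends on $r$.

\begin{pro}\label{pro:exp}
Let $t\in\hat T_c$ have $\sigma$-stable $W$-orbit. If $t\notin W\kappa$, then $V[t]$ has zero twisted character. The exponent function of $V[\kappa]$ is $n_\Theta$.
\end{pro}

\pf By Lemma \ref{lem:deform} we may assume that $\zeta_t$ is dominant. Let $M$ be its centralizer. The restriction of $V$ to $\cH_M$ is the Iwahori-fixed part of the normalized Jacquet module, compatibly with $\sigma$. For $z\in\C[X]^{W_M}$, the element $ze_M$ is the spherical function on $M(E)$ with Satake transform $z$. So Lemma \ref{lem:jacquet}, (B2) for $M$, and \eqref{eq:real} give
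\[
\sum_c z(c)\tr(e_M\sigma\mid V_c)=\sum_{v\in\mathcal D_M}\sum_\pi m_{v,\pi}\, z\big(v(\kappa Q^{\nu_{\chi_\pi}})\big).
\]
Here $c$ runs over the $\sigma$-stable $W_M$-orbits, and $\pi$ runs over the spherical constituents of $r_{P_v}\Theta$, with coefficients $m_{v,\pi}$.

Compare the coefficients of $c=W_M\cdot(t,\nu)$, for $\nu\in\fa^{\sigma_t}$. On the left we get $\tr(\sigma_t\mid V_{t,\nu})$, by Lemma \ref{lem:sph}. If $t\notin W\kappa$, we get zero on the right, and Lemma \ref{lem:indep} applies.

Otherwise write $t=v\kappa$ with $vR_H^+\subset R^+$. We may take $v\in\mathcal D_M$. Only this $v$ contributes, because the stabilizer of $\kappa$ is $W_H$. Since $R_M\cap R_t=\emptyset$, we have $H_v=T_0^H$ and $P_v=B_0^H$, and $W_M$ acts freely on the orbit of $t$. So the coefficient on the right is $n_\Theta(v^{-1}\nu)$. Assertion 2 of Lemma \ref{lem:deform} transports this from $t$ to $\kappa$.\qed

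\medskip
In particular, there is a virtual twisted $\HH(R_H)$-module with exponent function $n_\Theta$. By Lemma \ref{lem:indep}, its trace on $W_H\sigma_H$ is determined by $n_\Theta$. We call this trace $\Lambda_\Theta$. It depends neither on $r$ nor on $G$.

\subsection{Shintani descent}\label{sec:shintani}

For $\xi\in\Xi(T)$, let $u_\xi\in W_H\sigma_H$ be the type of the torus $\xi(T)$. It is well defined up to $W_H$-conjugacy.

\begin{pro}\label{pro:formula}
We have
\[
\Lift_b\Theta(f^G_{T,b,1})=\sum_{\xi\in\Xi(T)}\kappa_\xi(b)\,\Lambda_\Theta(u_\xi).
\]
\end{pro}

\pf We first put the data in standard position. After $\sigma$-conjugation we may assume that $b$ lifts an element $\tau\in\widetilde W$ of length zero. We may also assume that $K_y$ is the standard parahoric of a $\tau\sigma$-stable type $J$, and that the torus of $\mathsf G_y$ has type $w\in W_J$. Write $w\tau=x\bar w$ with $x\in X$ and $\bar w\in W$. Then Frobenius acts on $X_*(T)=X$ by $\bar w\sigma$, and the class in $B(T)$ of the original element $b$ is that of $x$. Moreover
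\[
\Xi(T)=\{v\in W/W_H: v^{-1}\bar w\sigma v\in W_H\sigma_H\},\qquad \kappa_\xi=v\kappa,\qquad u_\xi=v^{-1}\bar w\sigma v .
\]
As $Z_G$ is anisotropic, $\tau\sigma$ has finite order. Choosing $b$ in the group generated by $X(\varpi)$ and the Tits group, we get $b\in G(E)$ and $Nb=1$ for sufficiently divisible $r$. Put $\sigma_b=\Ad(b)\sigma$, so that $\sigma_b^r=\sigma^r$.

Let $K_y(L)\supset I(L)$ be the parahoric and Iwahori subgroups over $L$, and similarly over $E$. For $h\in K_y(E)$, Lang's theorem gives $a\in K_y(L)$ with $h=a^{-1}\sigma_b(a)$. Then $g=\sigma^r(a)a^{-1}$ lies in $K_y$. On each quotient of finite type, $h\mapsto g$ is the Shintani bijection from $\sigma_b$-conjugacy classes to conjugacy classes, and it preserves the orders of centralizers. So it matches the normalized Haar measures on the spaces of classes. By \eqref{eq:EtoF},
\[
\Lift_E\Theta(hb)=\Lift_b\Theta(g).
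\]
The map $m\mapsto am$ identifies
\[
\{m\in K_y(E)/I(E): m^{-1}h\sigma_b(m)\in IwI\}
\]
with the fixed points of $g^{-1}\sigma_b^r$ on the Deligne--Lusztig variety $Y_w$ of $\mathsf G_y$. Let $N_r(g)$ be the number of these fixed points. Averaging the characteristic function of $I(E)w\tau I(E)$ under twisted conjugation by $K_y(E)$, we obtain
\begin{equation}\label{eq:count}
\tr(T_{w\tau}\sigma\mid V)=\int_{K_y}\Lift_b\Theta(g)\,N_r(g)\,dg=:\Phi(r).
\end{equation}
By the Lefschetz formula, $N_r(g)$ is the alternating trace of $g^{-1}\sigma_b^r$ on $H_c^*(Y_w)$. So $\Phi$ is an exponential polynomial on the multiples $r$ of a fixed integer. Its value at $r=0$ is $\Lift_b\Theta(f^G_{T,b,1})$, by the definition of $R_T^1$ and because $R_T^1$ is integer-valued.

On the other hand, Lemma \ref{lem:deform} and Proposition \ref{pro:exp} give, for all $x'\in X$ and $w'\in W$,
\begin{equation}\label{eq:ind}
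\tr(\rho_0(x'w')\sigma\mid V)=\sum_{\substack{v\in W/W_H\\ v^{-1}w'\sigma v\in W_H\sigma_H}}(v\kappa)(x')\,\Lambda_\Theta(v^{-1}w'\sigma v).
\end{equation}
This does not depend on $r$. By Lemma \ref{lem:tits} there is therefore a single Laurent polynomial $P$ with $\Phi(r)=P(q^{r/2})$ for all sufficiently divisible $r>0$. Two exponential polynomials that agree on the positive multiples of an integer also agree at $0$. Hence $\Phi(0)=P(1)$, which is \eqref{eq:ind} for $x'w'=x\bar w$.\qed

\begin{cor}\label{cor:H}
We have $\Theta(f^H_{\xi,1})=\Lambda_\Theta(u_\xi)$.
\end{cor}

\pf If $H$ is adjoint, this is Proposition \ref{pro:formula} with $G=H$, $\kappa=1$ and $b=1$. We reduce to that case. Both sides are linear in $\Theta$, and the components of $\Theta$ with a given central character are stable. So we may assume that $\Theta$ has a central character $\omega$.

If $\omega$ is non-trivial on $Z_H(O)$, then $\Theta(f^H_{\xi,1})=0$ and $n_\Theta=0$. Otherwise $\omega$ extends to an unramified character of $H(F)$ of finite order. Twisting by its inverse changes neither side, so we may assume $\omega=1$.

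Now $\Theta$ is a function on the image $H^+$ of $H(F)$ in $H_{\rm ad}(F)$. This image has finite index and is a union of stable classes. The extension $\Theta'$ of $\Theta$ by zero is stable. It is a multiple of the character induced from $\Theta$, so it is of finite type.

Let $d$ be the index of the image of $K_H$ in $H_{\rm ad}(O)$. By Lang's theorem, $d$ is also the index of the image of $T_0^H(O)$ in $T^H_{0,\rm ad}(O)$. Since $H^+\cap H_{\rm ad}(O)$ is the image of $K_H$, we have
\[
\Theta'(f^{H_{\rm ad}}_{\xi,1})=d^{-1}\Theta(f^H_{\xi,1}).
\]
The Jacquet module of $\Theta'$ is the extension by zero of that of $\Theta$. Counting the unramified extensions of an exponent gives $n_{\Theta'}=d^{-1}n_\Theta$. Hence $\Lambda_{\Theta'}=d^{-1}\Lambda_\Theta$, and the adjoint case applies.\qed

\section{Transfer of Deligne--Lusztig functions}\label{sec:DL}

\subsection{The unipotent case}

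\begin{lem}\label{lem:isog}
Let $\pi:G\to G'$ be a homomorphism of unramified groups that induces an isomorphism of adjoint groups. Suppose that $(H,\kappa)$ is obtained by pull-back from $(H',\kappa')$. Then \eqref{eq:DL} with $\theta=1$ for $G'$ implies the same identity for $G$.
\end{lem}

\pf We may assume that ${}^L\eta$ is induced by the embedding for $G'$, so that the factors $\Delta_0$ agree. If the Kottwitz invariant of $\gamma$ in $\pi_1(G)$ is non-trivial, then both sides of \eqref{eq:DL} vanish. Suppose it is trivial. The kernel of $\pi_1(H)\to\pi_1(G)$ is the same for $G$ and $G'$. So the invariants of $\gamma^H$ and $\pi(\gamma^H)$ are both trivial or both non-trivial. It follows that on the stable classes of $\gamma$ and $\gamma^H$ the functions in \eqref{eq:DL} are the pull-backs of those for $G'$ and $H'$.

The left orbital integral is an integral over the $F$-points of the geometric conjugacy class of $\gamma$ in $G_b$, with weight $\kappa(\inv(\gamma,\cdot))$. The map $\pi$ identifies this variety and this weight with those for $\pi(\gamma)$. The same holds for $H$.

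It remains to compare the measures. Express them by gauge forms of the parahoric group schemes. The contributions of the roots are the same for $G$ and $G'$, and for $H$ and $H'$. The remaining factor depends only on the centralizers of $\gamma$ and $\pi(\gamma)$ and on the central tori of $G$ and $G'$. It is therefore the same on both sides of \eqref{eq:DL}.\qed

\begin{pro}\label{pro:unip}
Theorem \ref{thm:DL} holds for $\theta=1$.
\end{pro}

\pf Put $G_1=(G\times T_0^H)/Z_G$, with $Z_G$ embedded antidiagonally. Its center is the torus $T_0^H$. The dual of the multiplication map $(T_0^H\times T_0^H)/Z_G\to T_0^H$ gives a $\sigma_H$-fixed lift $\kappa_1$ of $\kappa$ to $\hat G_1$. Put $G'=G_1/A_{G_1}$. After multiplication by an element of $Z(\hat G_1)^\Gamma$, the lift $\kappa_1$ lies in $\hat G'$. Multiplying $\kappa$ by $z\in Z(\hat G)^\Gamma$ multiplies both sides of \eqref{eq:DL} by $z(b)$. So by Lemma \ref{lem:isog} we may assume that $Z_G$ is connected and anisotropic.

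Now all classes $\mu$ and $b$ in \eqref{eq:DL} are torsion. So \eqref{eq:DL} does not change if $\kappa$ moves in its coset under $(Z(\hat H)^\Gamma)^\circ$ while $R_\kappa$ stays the same. Torsion points are Zariski dense in this coset, so we may assume that $\kappa$ has finite order.

Let $f^H$ be a transfer of $f^G_{T,b,1}$. By Proposition \ref{pro:formula} and Corollary \ref{cor:H}, every $\Theta$ of finite type vanishes on $f^H-\sum_\xi\kappa_\xi(b)f^H_{\xi,1}$. Lemma \ref{lem:dense} completes the proof.\qed

\medskip
The next lemma follows the argument of \cite[Proposition 7.5]{Kot86b}.

\begin{lem}\label{lem:ram}
Let $\gamma\in G(F)$ be strongly regular with centralizer $S$, and let $\kappa\in\hat S^\Gamma$. If inertia does not act on $X_*(S)$ through $W_\kappa$, then $O^\kappa_\gamma(f^G_{T,b,\theta})=0$.
\end{lem}

\pf Let $\kappa_{\rm sc}\in\hat G_{\rm sc}$ have the same image as $\kappa$ in $\hat G_{\rm ad}$. The cocycle $\tau\mapsto\tau(\kappa_{\rm sc})/\kappa_{\rm sc}$ takes values in $Z(\hat G_{\rm sc})$, and so defines a character $\omega$ of $G_{b,\rm ad}(F)$. Conjugating a function by an element $g$ of this group multiplies its $\kappa$-orbital integral by $\omega(g)^{\pm1}$.

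Our function is invariant under $T_{\rm ad}(O)$. If its integral is non-zero, then $\omega$ is trivial on $T_{\rm ad}(O)$, which means that the cocycle is trivial on inertia. Inertia acts through $W$, and the stabilizer of $\kappa_{\rm sc}$ in $W$ is $W_\kappa$.\qed

\subsection{Descent}

Both sides of \eqref{eq:DL} vanish unless $\gamma$ is bounded. So let $\gamma=\gamma_s\gamma_u$ be its topological Jordan decomposition, and let $S$ be its centralizer. In this subsection Weyl groups are taken with respect to $S$. Let $W_s$ be the Weyl group of $G_{\gamma_s}$, and let $W_{H,s}$ be that of $H_{\gamma^H_s}$.

Let $\cA$ be the $W$-torsor of isomorphisms $T\to S$ over $\bar F$ given by conjugation in $G$. It carries a Galois action, and $\Xi(T)=(W_H\backslash\cA)^\Gamma$. For $a\in(W_s\backslash\cA)^\Gamma$, the element $t_a=a^{-1}(\gamma_s)$ lies in $T(O)$ and has order prime to $p$. The group $G_{t_a}$ is reductive over $O$, hence quasi-split. So $\gamma_u$ transfers along $a$ to an element $u_a\in G_{t_a}(F)$, unique up to stable conjugacy. The product $t_au_a$ is stably conjugate to $\gamma$.

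The following is a form of the reduction formulas of \cite[\S10]{DR09} and \cite[\S6]{KV12}.

\begin{lem}\label{lem:descent}
We have
\[
O^\kappa_\gamma(f^G_{T,b,\theta})=\sum_{a\in(W_s\backslash\cA)^\Gamma}\theta(t_a)\,\kappa(\inv(\gamma,t_au_a))\,O^\kappa_{u_a}(f^{G_{t_a}}_{T,b,1}).
\]
\end{lem}

\pf Identify $T(k)$ with the elements of $T(O)$ of order prime to $p$. For $t\in T(k)$, let $K_{t,y}$ be the parahoric subgroup of $(G_t)_b$ at $y$. We claim that for every integrable class function $\Psi$ on $K_y$,
\begin{equation}\label{eq:desc}
\int_{K_y}\Psi\, f^G_{T,b,\theta}=\sum_{t\in T(k)}\theta(t)\int_{u}\Psi(tu)\,f^{G_t}_{T,b,1}(u)\,du,
\end{equation}
where $u$ runs over the topologically unipotent elements of $K_{t,y}$.

If $\Psi$ is inflated from $\mathsf G_y(k)$, this is the character formula \cite[Theorem 4.2]{DL76}. In general it suffices to see that $\Psi$ has the same average on $tuK_y^+$ and on $tuK_{t,y}^+$, where $+$ denotes the pro-unipotent radical. On each Moy--Prasad quotient of $K_y^+$, the operator $1-\Ad(tu)$ is invertible modulo the $t$-fixed part. By successive approximation, the conjugation map $K_y^+\times tuK_{t,y}^+\to tuK_y^+$ takes the normalized measure to the normalized measure. This proves \eqref{eq:desc}.

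We have $D_G(tu)=D_{G_t}(u)$. So the Weyl integration formula turns \eqref{eq:desc} into
\[
O_{\gamma'}(f^G_{T,b,\theta})=\sum_t\theta(t)\sum_{u}O_{u}(f^{G_t}_{T,b,1}),
\]
where $u$ runs over the topologically unipotent classes in $(G_t)_b(F)$ with $tu$ conjugate to $\gamma'$. Sum over $\gamma'=\gamma_\mu$ with weights $\kappa(\mu)$, and group the $u$ into stable classes in $G_t$. The pairs consisting of $t$ and such a stable class are exactly the $(t_a,u_a)$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:DL}: } By Lemma \ref{lem:descent}, the left side of \eqref{eq:DL} is
\begin{equation}\label{eq:lhs}
\sum_{a\in(W_s\backslash\cA)^\Gamma}\theta(t_a)\,\Delta_0(\gamma^H,t_au_a)\,O^\kappa_{u_a}(f^{G_{t_a}}_{T,b,1}).
\end{equation}
Suppose first that inertia does not act on $X_*(S)$ through $W_{H,s}$. Then each term of \eqref{eq:lhs} vanishes, by Lemma \ref{lem:ram} for $G_{t_a}$. Also $(W_{H,s}\backslash\cA)^\Gamma$ is empty, so the right side of \eqref{eq:DL} vanishes by Lemma \ref{lem:descent} for $H$.

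Otherwise the quasi-split form of $H_{\gamma^H_s}$ is unramified. Embedding one of its unramified maximal tori in $H$ over $O$, we may replace $\gamma^H$ by a stable conjugate with $\gamma^H_s\in K_H$. Put $H'=H_{\gamma_s^H}$. By Lemma \ref{lem:descent} for $H$, the right side of \eqref{eq:DL} is
\begin{equation}\label{eq:rhs}
\sum_{a'\in(W_{H,s}\backslash\cA)^\Gamma}\theta(a'^{-1}\gamma_s)\,\kappa_{a'}(b)\,SO_{\gamma^H_u}(f^{H'}_{a',1}).
\end{equation}
Fix $a$, and write $t=t_a$, $u=u_a$. The group $H'$ is an unramified endoscopic group of $G_t$; let $\Delta_0'$ be its normalized transfer factor. By Proposition \ref{pro:unip}, the terms of \eqref{eq:rhs} with $a'$ lying over $a$ add up to
\begin{equation}\label{eq:term}
\theta(t)\,\Delta_0'(\gamma_u^H,u)\,O^\kappa_u(f^{G_t}_{T,b,1}).
\end{equation}
If no stable conjugate of $\gamma_u^H$ lies in $H'(O)$, then these terms vanish. So $O^\kappa_u(f^{G_t}_{T,b,1})=0$, and the term of $a$ in \eqref{eq:lhs} vanishes too.

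In the remaining case $SO_{\gamma^H_u}(1_{H'(O)})>0$, and we claim that $\Delta_0(\gamma^H,tu)=\Delta'_0(\gamma_u^H,u)$. The $F$-points of $G/G_t$ that conjugate $t$ into $K$ form the single orbit $K/G_t(O)$; see \cite[Proposition 7.1]{Kot86b}. Hence $O^\kappa_{tu}(1_K)=O^\kappa_u(1_{G_t(O)})$, and similarly for $H$. Applying (E1) to $G$ and to $G_t$ gives
\[
\Delta_0(\gamma^H,tu)\,O^\kappa_{tu}(1_K)=SO_{\gamma^H}(1_{K_H})=SO_{\gamma^H_u}(1_{H'(O)})=\Delta'_0(\gamma_u^H,u)\,O^\kappa_{tu}(1_K).
\]
The common value is non-zero, which proves the claim. So \eqref{eq:term} equals the term of $a$ in \eqref{eq:lhs} in every case.\qed

\section{Character identities}\label{sec:char}

We prove Theorem \ref{thm:char}. Twisting by a positive unramified character makes $\theta$ and $\theta^H$ unitary. Multiplying $\kappa$ by an element of $Z(\hat G)^\Gamma$ gives it finite order. Neither change affects the assertion. All representations involved are now tempered and supercuspidal, so by (E3) it suffices to consider elliptic elements.

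Both sides of the identity transform by $\theta$ under $A(F)$. Both vanish on elements that are not bounded modulo $A(F)$. So let $\gamma\in G(F)$ be bounded, elliptic and strongly regular, with centralizer $S$, and let $\gamma'=\gamma_{\mu_0}\in G_b(F)$. Write $f_\lambda=f^G_{T,\lambda,\theta}$, and let $f^H$ be the Deligne--Lusztig function on $K_H$ attached to $\theta$ and to the fixed embedding $T\subset H$. The formula for an induced character gives
\begin{equation}\label{eq:frob}
\Theta^\kappa_{b,\theta}(\gamma')=(-1)^{r_G-\dim A}\,\mathrm{vol}(S(F)/A(F))\sum_{\lambda\in B(T)_b}\kappa(\lambda)\,O_{\gamma'}(f_\lambda),
\end{equation}
where $A(O)$ has volume $1$. The same formula holds for $H$.

Put $\fK_S=\hat S^\Gamma/Z(\hat G)^\Gamma$, and define $\fK_T$ in the same way. These groups are finite, and $B(S)_b$ and $B(T)_b$ are torsors under their duals. Let $\kappa'\in\hat S^\Gamma$. If the endoscopic group $H'$ attached to $(S,\kappa')$ is unramified, then Theorem \ref{thm:DL} gives
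\[
\sum_{\mu\in B(S)_b}\kappa'(\mu)\,O_{\gamma_\mu}(f_\lambda)=\sum_{a\in(W_{\kappa'}\backslash\cA)^\Gamma}\kappa'_a(\lambda)\,\Delta_0(\gamma^{H'},\gamma)^{-1}SO_{\gamma^{H'}}(f^{H'}_{a,\theta}).
\]
If $H'$ is ramified, then the right sum is empty, and the left sum vanishes by Lemma \ref{lem:ram}.

Multiply by $\kappa'(\mu_0)^{-1}\kappa(\lambda)^{-1}$, and sum over $\kappa'\in\fK_S$ and $\lambda\in B(T)_b$. On the left only $\mu=\mu_0$ survives. On the right only the pairs $(\kappa',a)$ with $\kappa'_a\in\kappa Z(\hat G)^\Gamma$ survive, and for each we choose the representative $\kappa'$ with $\kappa'_a=\kappa$. These pairs correspond to the $\Gamma$-fixed points of $\cA/W(T,H)$, that is, to the stable classes $\gamma^H$ related to $\gamma$. For each of them, $a$ identifies $H'$ with $H$ and $f^{H'}_{a,\theta}$ with $f^H$. Therefore
\[
|\fK_S|\sum_\lambda\kappa(\lambda)^{-1}O_{\gamma'}(f_\lambda)=|\fK_T|\sum_{\gamma^H}\Delta_b(\gamma^H,\gamma')^{-1}SO_{\gamma^H}(f^H).
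\]
Apply this to $\theta^{-1}$ and take complex conjugates. Since $|\Delta_b|=D_G/D_H$, we obtain
\begin{equation}\label{eq:inv}
\sum_\lambda\kappa(\lambda)\,O_{\gamma'}(f_\lambda)=\frac{|\fK_T|}{|\fK_S|}\sum_{\gamma^H}\Delta_b(\gamma^H,\gamma')\frac{D_H(\gamma^H)^2}{D_G(\gamma')^2}\,SO_{\gamma^H}(f^H).
\end{equation}

Now use \eqref{eq:frob} and \eqref{eq:inv} for the group $H$, with $b=1$ and $\kappa=1$. The ratio $|\fK_T|/|\fK_S|$ is the same for $H$ as for $G$, because both of its terms change by the index $[Z(\hat H)^\Gamma:Z(\hat G)^\Gamma]$. This gives
\[
\mathcal S\Theta_{\theta^H}(\gamma^H)=(-1)^{r_H-\dim A}\,\mathrm{vol}(S(F)/A(F))\,\frac{|\fK_T|}{|\fK_S|}\,SO_{\gamma^H}(f^H).
\]
In particular $\mathcal S\Theta_{\theta^H}$ is stable on the elliptic set. Substituting this into \eqref{eq:inv} and \eqref{eq:frob} yields
\[
\Theta^\kappa_{b,\theta}(\gamma')=(-1)^{r_G-r_H}\Lift_b\mathcal S\Theta_{\theta^H}(\gamma').
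\]
By (E3), both the stability and this identity extend to all strongly regular elements.\qed

\end{document}
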